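\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Agr}{\mathrm{Agr}}
\newcommand{\agr}{\mathrm{agr}}
\newcommand{\lv}{\mathrm{lv}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Constant Degree Direct Product Testers with\\ Exponentially Small Soundness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bafna, Lifshitz and Minzer, and independently Dikstein, Dinur and Lubotzky, constructed bounded degree complexes whose $k$-faces support a direct product test with soundness tending to $0$ slowly with $k$. We construct bounded degree high-dimensional expanders with a $3$-query test of soundness $\delta=e^{-\Omega(k)}$. This matches the complete complex and is optimal. The degree is $\exp(O(\log^3(1/\delta)))$, and we show that for hypergraphs that are good samplers it cannot be made polynomial in $1/\delta$, with any constant number of queries. We also obtain the canonical $2$-query tester with $k=\poly(1/\delta)$, and a $2$-query tester in which both $k$ and the degree are $\poly(1/\delta)$.

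The main tools are a coboundary expansion theorem with coefficients in the orthogonal group, and a spectral decoding procedure that takes the place of lists and permutations.
\end{abstract}

\section{Introduction}
This paper asks how small the soundness of a linear size direct product tester can be. We show that it can be exponentially small in the size of the sets, as it is when all sets are available, and that the price is a degree quasi-polynomial in the inverse of the soundness.

\subsection{Direct Product Testers}
A \emph{table} $F$ on a $k$-uniform hypergraph with vertex set $[n]$ assigns a function $F[S]\colon S\to\Sigma$ to each hyperedge $S$. A \emph{$q$-query test} samples hyperedges $S_1,\ldots,S_q$ from a fixed distribution and compares their entries. It must accept if these agree on all pairwise intersections. We want acceptance with probability $\delta$ to imply a lower bound on
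\[
\Agr_\eta(F)=\max_{g\colon [n]\to\Sigma}\ \Pr_S\big[\dist(F[S],g|_S)\le\eta\big],
\]
where $\dist$ is relative Hamming distance. The least $\delta$ for which this holds is the \emph{soundness}. The encoding $g\mapsto(g|_S)_S$ should also amplify distance. We call the hypergraph a \emph{$(\gamma,\beta)$-sampler} if for every $B\subseteq[n]$, at most a $\beta$ fraction of the hyperedges have at least $(|B|/n+\gamma)k$ vertices in $B$.

The problem originates in~\cite{GS}, and it is well understood for the hypergraph of all $k$-sets. Two queries give soundness $k^{-\Omega(1)}$, and no better~\cite{DG}. Impagliazzo, Kabanets and Wigderson~\cite{IKW} introduced the $3$-query Z-test, and Dinur and Livni Navon~\cite{DL} proved that its soundness is $e^{-\Omega(k)}$. This order is optimal, as a random Boolean table passes with probability $2^{-O(k)}$.

\subsection{Direct Product Testers via High Dimensional Expanders}
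We write $X(k)$ for the faces of size $k$ of a simplicial complex $X$, and call $X$ $d$-dimensional if its top faces have size $d$. Its degree is the maximum number of faces containing a vertex. It is a \emph{$\lambda$ one-sided local spectral expander} if the graph of every link has second eigenvalue at most $\lambda$. The \emph{canonical tester} samples a top face, a subset $I$ of it of size $\sqrt k$, and two independent $k$-subsets of it containing $I$, and compares their entries on $I$.

Dinur and Kaufman~\cite{DK} analyzed this tester for $\delta$ close to $1$. The works~\cite{BM,DDcov} reduced the case of small $\delta$ to a form of coboundary expansion over symmetric groups. Bafna, Lifshitz and Minzer~\cite{BLM} and Dikstein, Dinur and Lubotzky~\cite{DDL} then constructed, for every $\delta>0$, complexes of degree $O_\delta(1)$ on which the canonical tester has soundness $\delta$. O'Donnell and Singer~\cite{OS} did the same with coset complexes, for $k\ge\exp(\poly(1/\delta))$.

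Recently Dikstein, Oppenheim and Valentiner-Branth~\cite{DOV} improved the relevant coboundary constant to an inverse polynomial, and with it the parameters of the PCP of~\cite{BMVY}. They also report a 2026 work of Dikstein and coauthors that obtains $2$-query PCPs of soundness $1/\poly\log n$ from complexes of constant dimension.

No $2$-query test goes below soundness $1/\poly(k)$. Dikstein and Hopkins~\cite{DH} obtained soundness $e^{-\Omega(k)}$ for a Z-test on a class of dense complexes, and raised the possibility of sparse testers with this soundness. To our knowledge, no bounded degree tester with soundness $k^{-\omega(1)}$ was known.

\subsection{Main Results}
\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $c>0$ such that the following holds for all large $k$. For infinitely many $n$ there is a $k$-dimensional complex $X$ on $n$ vertices, constructible in time $\poly(n)$, such that:
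\begin{enumerate}
\item $X$ is an $e^{-k/3}$ one-sided local spectral expander, and $X(k)$ is a $(\gamma,e^{-\Omega_\gamma(k)})$-sampler for each fixed $\gamma>0$.
\item There is a $3$-query test on $X(k)$ such that, over any alphabet, a table accepted with probability $\delta\ge e^{-ck}$ has $\Agr_\eta(F)\ge\delta/16$.
\item $X$ has degree at most $\exp(O(k^3))$.
\end{enumerate}
\end{theorem}

The same method gives the main theorem of~\cite{BLM}, for the same tester, with the soundness of the complete complex.

\begin{theorem}\label{thm:canonical}
There is $C$ such that the following holds for all $\eta,\gamma>0$, all large square $k$ and all $d\ge k^3$. There are infinitely many $d$-dimensional $\gamma$ one-sided local spectral expanders of degree $(d/\gamma)^{O(d^2)}$ on which every Boolean table that passes the canonical tester with probability at least $\delta$, where $k^{-1/C}\le\delta\le1/2$, has $\Agr_\eta(F)\ge\delta^C$.
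\end{theorem}

For hypergraphs, two queries suffice to make all parameters polynomial.

\begin{theorem}\label{thm:two}
For every $\eps\in(0,1/2)$ there are $k\le(1/\eps)^{O(1)}$ and infinitely many $k$-uniform $k$-regular hypergraphs that are $(\eps,\eps)$-samplers and have a $2$-query test with
\[
\Agr_\eps(F)\ge\Pr[\text{the test accepts }F]-\eps
\]
for all tables $F$ over all alphabets.
\end{theorem}

We know the constant-dimensional PCP mentioned above only from its description in~\cite{DOV}. It may well contain a form of Theorem~\ref{thm:two}, so we claim no priority for that theorem.

One would like a single tester with $k=O(\log(1/\delta))$ and degree $\poly(1/\delta)$. Our last result rules this out.

\begin{theorem}\label{thm:lower}
For every $q\ge2$ there are $C,\gamma>0$ such that the following holds. Let $\Delta\ge k\ge2$, let $n$ be large in terms of $q,k,\Delta$, and consider a $k$-uniform $(\gamma,\beta)$-sampler on $n$ vertices, each in at most $\Delta$ hyperedges. For every $q$-query test there is a table, over some alphabet, that has $\Agr_{1/2}(F)\le C\beta$ and is accepted with probability at least
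\[
\exp\Big(-C(\log\Delta)^{\frac{q-2}{q-1}}(\log k)^{\frac1{q-1}}\Big).
\]
\end{theorem}

In particular, any $3$-query tester with the sampling and soundness guarantees of Theorem~\ref{thm:main} has degree $\exp(\Omega(k^2/\log k))$. We do not close the gap between this bound and $\exp(O(k^3))$.

\subsection{Our Techniques}
\paragraph{Why orthogonal groups.} The following is motivation only. Earlier proofs attach a list of candidate functions to each region of the complex, and match neighboring lists by permutations. Below soundness $1/\poly(k)$, the candidates can form a continuous family, such as a circle: a set that guesses an angle agrees with its neighbors with probability $1/\poly(k)$. The obstruction to a global function is then a low-dimensional representation of the fundamental group, which may exist even if there are no small covers. We therefore build complexes without such representations (Lemma~\ref{lem:reps}), and prove that they are coboundary expanders over $O(D)$ in the Frobenius norm (Theorem~\ref{thm:stab}).

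\paragraph{Decoding.} In place of a list, we attach to each region the top eigenspace of the covariance matrix of the table. Neighboring eigenspaces are nearly isometric, which gives a nearly flat cochain with values in $O(D)$. Trivializing it produces the global function (Theorem~\ref{thm:decode}). Our regions are product spaces, so a test that is sound on product spaces becomes sound on the complex (Lemma~\ref{lem:transfer}).

\paragraph{Borrowed ideas.} Our complexes are variants of the coset complexes of~\cite{KO,GV}, and the use of $p$-torsion to kill cohomology comes from~\cite{KOW}. Links are treated by the cones method in its group-theoretic form~\cite{Gromov,KO21}. Their product structure is also exploited in~\cite{BLM,DOV}. The passage from links to the whole complex follows the pattern of~\cite{KKL,EK,DDcob}, with a correction step in the spirit of~\cite{Kazhdan,DGLT}.

\section{Preliminaries}
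We write $A\lesssim B$ for $A=O(B)$, with an absolute constant. The Euclidean or Hilbert--Schmidt norm is $|\cdot|$, and $\|a\|=(\E|a|^2)^{1/2}$ for a random $a$. Commutators are $[a,b]=aba^{-1}b^{-1}$. Two tuples in a product space are \emph{$\rho$-correlated} if they are equal on a random \emph{shared set}, which contains each coordinate independently with probability $\rho$, and are independent elsewhere.

\subsection{Cited Results}
\begin{fact}[\cite{St}, \cite{FH}]\label{fact:sl2}
Let $p$ be an odd prime, and let $h^{(p)}$ be the entrywise $p$th power of $h$. For $0\le a,b<p$, the representation $h\mapsto\Sym^a(h)\otimes\Sym^b(h^{(p)})$ of $\SL_2(\F_{p^2})$ is absolutely irreducible. Every nontrivial complex representation of $\SL_2(\F_{p^2})$ has dimension at least $(p^2-1)/2$.
\end{fact}

The Steinberg group $\mathrm{St}_N(A)$ of a ring $A$ has generators $y_{ab}(r)$, for $a\ne b$ and $r\in A$. Its relations say that $y_{ab}$ is additive, that $[y_{ab}(r),y_{a'b'}(s)]=1$ if $b\ne a'$ and $a\ne b'$, and that $[y_{am}(r),y_{mb}(s)]=y_{ab}(rs)$. The next fact combines the vanishing of $K_2$ with stability for semilocal rings.

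\begin{fact}[\cite{St,DS,vdK}]\label{fact:k2}
If $A$ is a finite product of rings $\F_Q[\epsilon]/(\epsilon^2)$ with $Q$ odd, and $N\ge5$, then $\mathrm{St}_N(A)\to\SL_N(A)$ is an isomorphism.
\end{fact}

\begin{fact}[Reverse hypercontractivity~\cite{MOS}]\label{fact:rhc}
There is an absolute constant $c_0$ such that if $\mathcal A,\mathcal B$ are subsets of measure at least $\sigma$ in a power of a finite probability space, then a $\frac12$-correlated pair lies in $\mathcal A\times\mathcal B$ with probability at least $\sigma^{c_0}$.
\end{fact}

The last fact is used only for Theorem~\ref{thm:canonical}.

\begin{fact}[\cite{DG,IKW}]\label{fact:V}
There is $C$ such that the following holds for all $\eta>0$, large $k$ and $k^{-1/C}\le\delta\le1/2$. Let $F$ be a Boolean table on all $k$-subsets of a set of size at least $k^C$. If the entries of two random sets meeting in $\sqrt k$ points agree there with probability at least $\delta$, then $\Agr_\eta(F)\ge\delta^C$.
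\end{fact}

\subsection{The Complexes}
Fix $d\ge1$ and a prime $p\ge10^6d^2$. Put $M=10d$, $N=5M$ and $\lambda=500d/\sqrt p$.

\paragraph{Local groups.} The \emph{level} of $a\in\Z$ is $\lv(a)=\lfloor a/5\rfloor$. A \emph{root} is a pair $(a,b)$ with $a\not\equiv b\pmod N$ such that either $\lv(a)<\lv(b)$, or $\lv(a)=\lv(b)$ is even. We identify $(a,b)$ with $(a+N,b+N)$. The root has \emph{height} $\lv(b)-\lv(a)$, and it \emph{crosses the cuts} $\lv(a),\ldots,\lv(b)-1\in\Z_M$. For $r\in\F_p$ let
\[
e_{ab}(r)=1+r\,t^{\lfloor b/N\rfloor-\lfloor a/N\rfloor}E_{a\bmod N,\,b\bmod N}\in\SL_N(\F_p[t]),
\]
where $E_{a,b}$ is a matrix unit. Equivalently, $e_{ab}(r)$ is an elementary $N$-periodic $\Z\times\Z$ matrix over $\F_p$.

For nonempty $I\subseteq\Z_M$, let $G_I$ be generated by the $e_{ab}(r)$ whose roots cross no cut in $I$. The cuts in $I$ divide the cycle of levels into arcs. In the periodic picture, $G_I$ is a direct product, over the arcs, of groups of block upper triangular matrices with $5\times5$ blocks. The diagonal blocks lie in $\SL_5(\F_p)$ at even levels and are the identity at odd levels. Hence $G_I\cap G_J=G_{I\cup J}$.

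Let $L=G_{\Z_M}$, and let $U_c\cong\F_p^{5\times5}$ be generated by the roots of height $1$ crossing $c$. Then $L$ normalizes each $U_c$, and $G_I=L\ltimes\ip{U_c:c\notin I}$. The groups $U_c$ and $U_{c'}$ commute unless $c'=c\pm1$.

\paragraph{The finite quotient.} Take an even $\ell>4N$ and distinct monic irreducible $\pi_1,\pi_2\in\F_p[t]$ of degree $\ell$. Put $\pi=\pi_1\pi_2$, $Q=p^\ell$ and $R=\F_p[t]/(\pi)=\F_Q\times\F_Q$. Define
\[
H=\Big\{\big(\Sym^{N-1}(h),\ \Sym^{N/2-1}(h)\otimes h^{(p)}\big):h\in\SL_2(\F_{p^2})\Big\}\le\SL_N(R),\qquad\Omega=\SL_N(R)/H.
\]
The group generated by $L$ and all the $U_c$ contains every $e_{ab}(r)$. As $t$ is invertible in $R$, it maps onto $\SL_N(R)$, so it acts transitively on $\Omega$.

\begin{lemma}\label{lem:free}
If $\sigma\in G_{\{c\}}G_{\{c'\}}$ fixes a point of $\Omega$, then $\sigma=1$.
\end{lemma}
\begin{proof}
The entries of $\sigma$ have degree at most $2$. Its value at $t=0$ is block triangular with identity blocks at odd levels, so it has the eigenvalue $1$ with multiplicity at least $N/2$. Modulo $\pi$, the matrix $\sigma$ is conjugate to the element of $H$ given by some $h$.

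A coefficient $\psi(t)$ of the characteristic polynomial of $\sigma$ has degree at most $2N$, and modulo $\pi_1$ it satisfies a quadratic equation over $\F_p$. Since $\ell>4N$, the equation holds identically, and $\psi$ is constant. Thus $\Sym^{N-1}(h)$ has the eigenvalue $1$ with multiplicity at least $N/2$. Its eigenvalues are $z^{N-1},z^{N-3},\ldots,z^{1-N}$, where $z$ is an eigenvalue of $h$. The exponents are odd, so for $z\ne1$ at most $\lceil N/3\rceil$ of these equal $1$. Hence $h$ is unipotent.

Now $(\sigma-1)^{N/2+1}$ vanishes modulo $\pi_2$, and therefore vanishes, by its degree. If $h\ne1$, then $\Sym^{N-1}(h)$ is a single Jordan block of size $N$, a contradiction. So $h=1$, and $\sigma=1$ by its degree.
\end{proof}

\paragraph{Faces.} Let $\omega\in\Omega$ be uniform. Its \emph{face of type $I$} is the orbit $\omega_I=G_I\omega$. By Lemma~\ref{lem:free}, each $G_I$ acts freely, and $\omega_I\cap\omega_J=\omega_{I\cup J}$. So faces are determined by their vertices $\omega_{\{c\}}$. A function on $\Omega$ has \emph{type $I$} if it depends only on $\omega_I$. We write $\E_I$ for conditional expectation given $\omega_I$, and $\E_\emptyset=\E$.

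Give the cut $c$ the \emph{color} $\dist(c,10\Z)\in\{0,\ldots,5\}$. Let $C_i$ be the set of cuts of color $i$, and let $v_i=\omega_{C_i}$. The \emph{points} are the vertices $x_j=\omega_{\{10j\}}$, for $j\in[d]$. Our complex $X=X(d,p,\ell)$ is the $d$-partite complex with top faces $v_0=\{x_1,\ldots,x_d\}$. Its degree is at most $2^dp^{N^2}$. Its number of vertices $n$ tends to infinity with $\ell$, and $X$ can be built in time $\poly(n)$ by listing $\SL_N(R)$.

We call $\tau=v_5$ a \emph{region}, and write $x=x_j$ for a uniform $j$. For a face $v$, let $S_v$ be the set of points that occur with $v$. The product structure of $G_{C_i}$ has two consequences.
\begin{enumerate}
\item Given $v_i$, the faces of smaller colors are independent of those of larger colors. So $x,v_1,v_2,v_3,\tau$ is a Markov chain, and $S_{v_1}\subseteq S_{v_2}\subseteq S_{v_3}\subseteq S_\tau$.
\item Given $v_i$ with $i\ge1$, the points $x_1,\ldots,x_d$ are independent, and each is uniform on a set of size $p^{25i^2}$.
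\end{enumerate}
Indeed, up to a factor from $L$, an element of $G_{C_i}$ is a product of commuting factors, one for each arc. The factor of an arc changes only the vertices whose cuts lie inside that arc.

\subsection{Spectral Expansion}
The following uses the standard method of angles between subgroups~\cite{DJ,KO}.

\begin{lemma}\label{lem:exp}
For all $I,J\subseteq\Z_M$, the operator $\E_I\E_J-\E_{I\cap J}$ has norm at most $\lambda$.
\end{lemma}
\begin{proof}
Let $P_K$ project onto the functions invariant under all $U_c$ with $c\in K$. Put $Q_c=1-P_c$ and $\lambda_0=p^{-1/2}$. The projection onto $L$-invariant functions commutes with each $P_K$, so it suffices to show $\|P_KP_{K'}-P_{K\cup K'}\|\le\lambda$.

Decompose $L^2(\Omega)$ according to the characters $\chi$ of $[U_c,U_{c+1}]$, which is central in $\ip{U_c,U_{c+1}}$. For trivial $\chi$, the projections $P_c$ and $P_{c+1}$ commute. For nontrivial $\chi$ and $b\in U_{c+1}$, we have $P_cbP_c=0$ unless $\chi([\,\cdot\,,b])$ is trivial on $U_c$. Such $b$ form a proper subgroup, so $\|P_cP_{c+1}P_c\|\le1/p$ on this component. Hence $\|P_cP_{c+1}-P_{\{c,c+1\}}\|\le\lambda_0$.

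Consequently $\|P_cP_{c+1}-P_{c+1}P_c\|\le2\lambda_0$, and by Jordan's lemma on two projections, $Q_cQ_{c+1}+Q_{c+1}Q_c\succeq-\lambda_0(Q_c+Q_{c+1})$. All other pairs commute. So $\mathcal L=\sum_{c\in K}Q_c$ satisfies $\mathcal L^2\succeq(1-2\lambda_0)\mathcal L\succeq\mathcal L/2$.

Let $\Pi$ be a product in which each $P_c$, $c\in K$, occurs once or twice. Moving $P_c$ to the front shows $\|Q_c\Pi\|\le8\lambda_0$. Therefore $\|\Pi-P_K\|=\|(1-P_K)\Pi\|\le2\|\mathcal L\Pi\|\le16M\lambda_0$. Apply this to $K$, $K'$ and $K\cup K'$.
\end{proof}

For Hilbert space valued functions $a$ of type $I$ and $b$ of type $J$, we obtain
\begin{align}
\|{\textstyle\E_J}a-{\textstyle\E_{I\cap J}}a\|&\le\lambda\|a-{\textstyle\E_{I\cap J}}a\|\le\lambda\|a\|,\label{eq:sample}\\
\|a-{\textstyle\E_{I\cap J}}a\|&\le2\|a-b\|.\label{eq:poincare}
\end{align}
The second follows from the first, since $\|a-\E_Ja\|\le\|a-b\|$ and $\lambda\le1/2$. Both also hold inside each face of type $I\cap J$, as the operators preserve these faces. In particular, $X$ is a $\lambda$ one-sided local spectral expander.

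\section{The Base Case: Links and the Fundamental Group}\label{sec:groups}
Let $B$ be a set of three colors. We treat two cases together.
\begin{itemize}
\item In the \emph{global case} we use all roots, and $K_i=G_{C_i}$ for $i\in B$.
\item In the \emph{local case} we fix a color $j\notin B$, use only the roots crossing no cut of color $j$, and put $K_i=G_{C_i\cup C_j}$. These roots have height at most $9$.
\end{itemize}
A \emph{word} is an element of the free product of the three groups $K_i$. A \emph{gluing relator} identifies the two copies of an element of $K_i\cap K_{i'}$. Let $\widehat G$ be the quotient by the gluing relators. The \emph{area} of a word is the least number of conjugates of gluing relators and their inverses whose product is that word. A root is \emph{short} if it avoids some color of $B$. It then gives one-letter words $\hat e_{ab}(r)$, defined up to gluing.

\subsection{Deriving the Steinberg Relations}
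Derivations of the following kind are classical; compare~\cite{KM,KOW}. Congruences are modulo $N$.

\begin{lemma}\label{lem:steinberg}
There are words $\hat e_{ab}(r)$ for all roots, which represent $e_{ab}(r)$, extend those of the short roots, and satisfy in $\widehat G$:
\begin{enumerate}
\item[(R1)] $\hat e_{ab}(r)\hat e_{ab}(s)=\hat e_{ab}(r+s)$.
\item[(R2)] $[\hat e_{ab}(r),\hat e_{a'b'}(s)]=1$ if $b\not\equiv a'$ and $a\not\equiv b'$.
\item[(R3)] $[\hat e_{am}(r),\hat e_{mb}(s)]=\hat e_{ab}(rs)$ if $a\not\equiv b$.
\end{enumerate}
The lengths of the words and the areas of the relations are bounded in terms of the heights alone.
\end{lemma}
\begin{proof}
Roots that together cross at most two cuts avoid a common color of $B$, so their relations hold in one $K_i$. The same is true of (R1) and (R3) when $(a,b)$ is short. Call $m$ a \emph{split} of $(a,b)$ if $\lv(a)<\lv(m)<\lv(b)$ and $m\not\equiv a,b$.

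\emph{Step 1: if (R3) holds for all splits of roots of height at most $h$, then (R2) holds for roots of height at most $h$.} We induct on the sum of the two heights. If both are at most $1$ we are done. Otherwise, say $(a,b)$ has height at least $2$. A level has five indices, so there is a split $m\not\equiv a',b'$. Then $\hat e_{ab}(r)=[\hat e_{am}(r),\hat e_{mb}(1)]$, and both entries commute with $\hat e_{a'b'}(s)$ by induction.

\emph{Step 2: an identity.} Let $a,m,m',b$ be incongruent, and let $\alpha=\hat e_{am}(r)$, $\beta=\hat e_{mm'}(s)$ and $\gamma=\hat e_{m'b}(s')$. Suppose that (R3) holds for $[\alpha,\beta]$ and $[\beta,\gamma]$, and that (R2) holds for these five elements. Then $\alpha$ commutes with $\gamma$, while $[\beta,\gamma]$ commutes with $[\alpha,\beta]$ and with $\gamma$. Using $[xy,z]=x[y,z]x^{-1}[x,z]$ we get
\[
\alpha[\beta,\gamma]\alpha^{-1}=[[\alpha,\beta]\beta,\gamma]=[[\alpha,\beta],\gamma]\cdot[\beta,\gamma].
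\]
That is,
\begin{equation}\label{eq:assoc}
[\hat e_{am}(r),\hat e_{mb}(ss')]=[\hat e_{am'}(rs),\hat e_{m'b}(s')].
\end{equation}

\emph{Step 3: induction on height.} Let $(a,b)$ be a root that is not short, so that its height is at least $3$. Suppose that (R3) holds for splits of all lower roots. By Step 1, \eqref{eq:assoc} applies to any two incongruent splits at different levels. Such pairs connect all the splits, as there are at least two intermediate levels with at least three splits each. So $[\hat e_{am}(r),\hat e_{mb}(s)]$ depends only on $rs$, and not on the split $m$. We define $\hat e_{ab}(rs)$ to be this element. This gives (R3) for all splits, and (R2) in general.

\emph{Step 4: the other relations.} If $\lv(m)=\lv(a)$, then (R3) follows from \eqref{eq:assoc} with $m'$ at level $\lv(a)+1$. The case $\lv(m)=\lv(b)$ is symmetric. For (R1), take a split $m$ at level $\lv(a)+1$, expand $[\hat e_{am}(r)\hat e_{am}(s),\hat e_{mb}(1)]$, and use (R2).

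Each step uses a bounded number of earlier relations, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:area}
In the local case, there are words $w_\sigma$ representing the elements $\sigma\in G_{C_j}$ such that $w_{s\sigma}^{-1}\,s\,w_\sigma$ has area $O(d^2)$ for all $\sigma$, all $i\in B$ and all $s\in K_i$.
\end{lemma}
\begin{proof}
The group $G_{C_j}$ is a product of at most $2d$ groups of $m\times m$ matrices with $m\le50$. Write the component of $\sigma$ in each factor as an ordered product of root elements of positive height, followed by $O(1)$ root elements from $L$. This defines $w_\sigma$.

Inside $K_i$, the element $s$ is a product of $O(d)$ root elements. Each is moved to its own factor with $O(d)$ uses of (R2). The normal form of that factor is then restored by the usual collection process. This takes $O(1)$ uses of (R1)--(R3) and of relations in $L$, and the latter hold in every $K_i$.
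\end{proof}

\subsection{No Small Representations}
In the global case, $\widehat G$ acts transitively on $\Omega$. Let $\Gamma\le\widehat G$ be the stabilizer of the coset $H$.

\begin{lemma}\label{lem:reps}
Every unitary representation $\varrho$ of $\Gamma$ of dimension less than $p$ is trivial.
\end{lemma}
\begin{proof}
For distinct $a,b\in\{0,\ldots,N-1\}$, put $I_{ab}=\F_p[t]$ if $(a,b)$ is a root, and $I_{ab}=t\F_p[t]$ otherwise. For $r=\sum r_it^i\in I_{ab}$ let $y_{ab}(r)=\prod_i\hat e_{a,b+iN}(r_i)$. These elements generate $\widehat G$, and by Lemma~\ref{lem:steinberg} they satisfy the relations of the Steinberg group. Let $\Lambda$ be the normal subgroup of $\widehat G$ generated by the $y_{ab}(r)$ with $\pi^2\mid r$.

We first show that $\varrho$ is trivial on $\Lambda$. For such a generator, choose $m\ne a,b$ as follows. If $(a,b)$ is a root, take $m$ at an even level in $[\lv(a),\lv(b)]$. Otherwise take $m$ at level $0$. In both cases $r/\pi\in I_{am}$ and $\pi\in I_{mb}$, and
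\[
y_{ab}(r)=[y_{am}(r/\pi),\,y_{mb}(\pi)].
\]
Both entries lie in the kernel of $\widehat G\to\SL_N(R)$, which is normal and contained in $\Gamma$. So every conjugate $z$ of $y_{ab}(r)$ is the commutator of two elements of $\Gamma$ that commute with $z$, and $z^p=1$. These two elements preserve each eigenspace of $\varrho(z)$. If the eigenvalue is $\zeta$ and the dimension is $D'$, then taking determinants gives $\zeta^{D'}=1$. As $\zeta^p=1$ and $D'<p$, we get $\zeta=1$.

Put $A=\F_p[t]/(\pi^2)\cong R[\epsilon]/(\epsilon^2)$. Each $I_{ab}$ maps onto $A$, so we have maps $\mathrm{St}_N(A)\to\widehat G/\Lambda\to\SL_N(A)$, the first of which is onto. By Fact~\ref{fact:k2} both are isomorphisms. Hence
\[
\Gamma/\Lambda=H\ltimes\big(\mathfrak{sl}_N(\F_Q)\oplus\mathfrak{sl}_N(\F_Q)\big).
\]
By Fact~\ref{fact:sl2}, $\varrho$ is trivial on $H$. It is therefore trivial on all elements $hYh^{-1}-Y$ of either summand. These generate an $\F_Q$-subspace. Since $p\nmid N$, its annihilator under the trace form on all matrices is the commutant of $H$, which consists of the scalars by Fact~\ref{fact:sl2}. So the subspace is the whole summand.
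\end{proof}

\section{A Local to Global Theorem for Coboundary Expansion over $O(D)$}
In this section a set of colors stands for the union of its cuts. For example, $\E_{ij}=\E_{C_i\cup C_j}$.

A \emph{cochain} on a triple $B$ of colors consists of functions $f_{ii'}\colon\Omega\to O(D)$ of type $\{i,i'\}$, for $i,i'\in B$, with $f_{ii}=1$ and $f_{i'i}=f_{ii'}^{-1}$. For $B=\{i,i',i''\}$ put
\[
\kappa=|f_{ii'}f_{i'i''}f_{i''i}-1|^2,\qquad\eps(f)=(\E\kappa)^{1/2}.
\]
These do not depend on the order of the colors. A \emph{gauge} is a family of functions $o_i\colon\Omega\to O(D)$ of type $i$. Replacing $f_{ii'}$ by $o_if_{ii'}o_{i'}^{-1}$ preserves $\eps(f)$.

\begin{theorem}\label{thm:stab}
There is $C$ such that if $p\ge Cd^{10}D$, then for every cochain $f$ on $\{1,2,3\}$ there is a gauge with $\|f_{ii'}-o_io_{i'}^{-1}\|\le Cd^4\sqrt D\,\eps(f)$ for all $i,i'$.
\end{theorem}

\subsection{Solving on Links}
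Fix a color $i_0\in B$. For $s\in K_i$ define the \emph{transport} $T(s,\omega)=f_{i_0i}(s\omega)f_{ii_0}(\omega)$. It satisfies $T(ss',\omega)=T(s,s'\omega)T(s',\omega)$, and we extend it to all words by this rule. If $s\in K_i\cap K_{i'}$, then $f_{ii'}(s\omega)=f_{ii'}(\omega)$. So the transports of the two copies of $s$ differ by at most
\begin{equation}\label{eq:glue}
\sqrt{\kappa(s\omega)}+\sqrt{\kappa(\omega)}.
\end{equation}

\begin{lemma}\label{lem:flat}
If $D<p$ and $\eps(f)=0$, then $f_{ii'}=o_io_{i'}^{-1}$ for some gauge.
\end{lemma}
\begin{proof}
We use the global case. By \eqref{eq:glue}, $T$ is defined on $\widehat G$. Let $\omega_0=H$. The map $T(\cdot,\omega_0)$ is a representation of $\Gamma$, so it is trivial on $\Gamma$ by Lemma~\ref{lem:reps}. Hence $h(\sigma\omega_0)=T(\sigma,\omega_0)$ is well defined. The function $o_i=f_{ii_0}h$ is $K_i$-invariant, and $o_io_{i'}^{-1}=f_{ii_0}f_{i_0i'}=f_{ii'}$.
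\end{proof}

\begin{lemma}\label{lem:link}
For $j\notin B$ there are $h_{ij}\colon\Omega\to O(D)$ of type $\{i,j\}$, for $i\in B$, such that pointwise
\[
{\textstyle\E_j}|f_{ii'}h_{i'j}-h_{ij}|^2\lesssim d^4\,{\textstyle\E_j}\kappa.
\]
\end{lemma}
\begin{proof}
We use the local case, and work inside one orbit of $G_{C_j}$. By \eqref{eq:glue} and the triangle inequality, a word $w$ of area $a$ has $\E_j|T(w,\cdot)-1|^2\le4a^2\E_j\kappa$.

For $\omega_0$ in the orbit, define $h(\sigma\omega_0)=T(w_\sigma,\omega_0)$. This is well defined because the action is free. For $s\in K_i$ and $\omega=\sigma\omega_0$ we have
\[
|(f_{ii_0}h)(s\omega)-(f_{ii_0}h)(\omega)|=|T(w_{s\sigma}^{-1}sw_\sigma,\omega_0)-1|.
\]
By Lemma~\ref{lem:area}, some $\omega_0$ makes the mean square of this quantity, over $i$, $s$ and $\sigma$, at most $O(d^4)\E_j\kappa$. On each $K_i$-orbit, let $h_{ij}$ be the value of $f_{ii_0}h$ that is closest in mean square to its other values there. The lemma follows, since $|f_{ii'}f_{i'i_0}-f_{ii_0}|^2\le\kappa$.
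\end{proof}

\subsection{The Inductive Step}
Let $B'$ be the three colors outside $B$. Cochains $f$ on $B$ and $f'$ on $B'$ \emph{fit within $\eta$} if there are $h_{ij}\colon\Omega\to O(D)$ of type $\{i,j\}$ such that
\[
\|f_{ii'}h_{i'j}-h_{ij}\|\le\eta,\qquad\|h_{ij}f'_{jj'}-h_{ij'}\|\le\eta\qquad(i,i'\in B,\ j,j'\in B').
\]
This relation is symmetric, by inverting the $h_{ij}$.

\begin{lemma}\label{lem:improve}
If $\eps(f)=\eps$, then some cochain $f'$ on $B'$ fits $f$ within $O(d^2\eps)$ and has $\eps(f')\lesssim\eps'$, where $\eps'=d^4(\eps^2+\lambda\sqrt D\eps)$.
\end{lemma}
\begin{proof}
Take $h_{ij}$ from Lemma~\ref{lem:link}, and put $e_j=\sum_{i,i'}|f_{ii'}h_{i'j}-h_{ij}|^2$, a function of type $B\cup\{j\}$. Both $\kappa$ and $e_j$ are $O(D)$ pointwise. So $\|\kappa\|\lesssim\sqrt D\eps$ and $\|e_j\|\lesssim d^2\sqrt D\eps$. Using \eqref{eq:sample} twice, for distinct $j,j'\in B'$,
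\[
\|{\textstyle\E_{jj'}}e_j\|\le\|{\textstyle\E_j}e_j\|+\lambda\|e_j\|\lesssim d^4(\eps^2+\lambda\|\kappa\|)+\lambda\|e_j\|\lesssim\eps'.
\]

Let $u^i_{jj'}=h_{ij}^{-1}h_{ij'}$. Then $|u^i_{jj'}-u^{i'}_{jj'}|^2\lesssim e_j+e_{j'}$. Omitting the subscripts $jj'$, put
\[
u=u^{i_0},\qquad m={\textstyle\E_{jj'}}u,\qquad\xi=u-m,\qquad V={\textstyle\E_{jj'}}|\xi|^2.
\]
Applying \eqref{eq:poincare} inside the faces of type $\{j,j'\}$ gives $V\lesssim\E_{jj'}(e_j+e_{j'})$. Hence $\|V\|\lesssim\eps'$ and $\|\xi\|\lesssim d^2\eps$.

Let $f'_{jj'}$ be an orthogonal matrix nearest to $m$, chosen so that $f'_{j'j}$ is its inverse. Then $|f'-u|\le2|\xi|$, so $f'$ fits $f$ within $O(d^2\eps)$. Also $m^Tm=1-\E_{jj'}\xi^T\xi$. Summing $1-\sigma\le1-\sigma^2$ over the singular values $\sigma$ of $m$ gives $|f'-m|\le V$.

The product of the three matrices $u$ around $B'$ is exactly $1$. Substitute $u=m+\xi$, expand, and apply $\E_{B'}$. The matrices $m$ have type $B'$ and operator norm at most $1$, and $\xi$ has operator norm at most $2$. So the product of the three matrices $m$ differs from $1$ by
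\[
O\Big(\sum_{j\ne j'}\big(|{\textstyle\E_{B'}}\xi_{jj'}|+{\textstyle\E_{B'}}|\xi_{jj'}|^2\big)\Big).
\]
The function $\xi$ has type $\{i_0,j,j'\}$, and $\E_{jj'}\xi=0$. Thus \eqref{eq:sample} gives $\|\E_{B'}\xi\|\le\lambda\|\xi\|$ and $\|\E_{B'}|\xi|^2\|\lesssim\|V\|+\lambda\sqrt D\|\xi\|$. Both are $O(\eps')$, and so is $\|f'-m\|$.
\end{proof}

\begin{lemma}\label{lem:unique}
If cochains $f$ and $f''$ on $B$ both fit $f'$ within $\eta$, then there is a gauge with $\|f_{ii'}-o_if''_{ii'}o_{i'}^{-1}\|\lesssim\eta$.
\end{lemma}
\begin{proof}
Let $h$ and $\tilde h$ witness the two fits, and put $w_{ij}=h_{ij}\tilde h_{ij}^{-1}$. Then $\|w_{ij}-w_{ij'}\|\le2\eta$. By \eqref{eq:poincare} and rounding to $O(D)$, there is $o_i$ of type $i$ with $\|w_{ij}-o_i\|\lesssim\eta$. Up to errors $O(\eta)$, we get $f_{ii'}=h_{ij}h_{i'j}^{-1}=o_i\tilde h_{ij}\tilde h_{i'j}^{-1}o_{i'}^{-1}=o_if''_{ii'}o_{i'}^{-1}$.
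\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $c>0$ be a small absolute constant. If $\eps(f)>c/d^4$, the claim is trivial, as $O(D)$ has diameter $2\sqrt D$. Otherwise, for large $C$, Lemma~\ref{lem:improve} at least halves $\eps(f)$. Apply it from $B$ to $B'$ and back, and then apply Lemma~\ref{lem:unique}. We obtain a cochain on $B$ within $O(d^2\eps(f))$ of $f$ whose error is at most $\eps(f)/4$. Iterating gives a Cauchy sequence. Its limit has error $0$ and lies within $O(d^2\eps(f))$ of $f$. Now use Lemma~\ref{lem:flat}.
\end{proof}

\section{From Coboundary Expansion to Decoding}
A \emph{partial table on regions} assigns a function $G(\tau)\colon S_\tau\to\Sigma$ to some of the regions $\tau$. Sample $v=v_1$, and then $\tau,\tau'$ independently given $v$. Let $\agr$ be the fraction of $S_v$ on which $G(\tau)$ and $G(\tau')$ agree, or $0$ if one of them is undefined.

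\begin{theorem}\label{thm:decode}
There is $C$ such that the following holds for $\eps,\eta\in(0,1/2)$, odd $m$ and $p\ge(dm/\eps\eta)^C$. For every partial table on regions there is $g\colon X(1)\to\Sigma$ with
\[
\Pr_\tau\big[G(\tau)\text{ is defined and }\dist(G(\tau),g|_{S_\tau})\le5\eta\big]\ge\E[\agr^m]-(1-\eta)^m-\eps.
\]
\end{theorem}
\begin{proof}
Regard the symbols as the standard basis of $\R^\Sigma$, and undefined entries as $0$. Write $G(\tau,x)$ for the value at $x$. Put $\theta=\frac12(\eps/4m)^2$. We write $a\approx b$ if $\|a-b\|\le\lambda(2d/\theta)^{O(1)}$. For large $C$ this error is far smaller than $\eps\eta/m$.

\paragraph{Local spectra.} For a face $v$ of color $1$, $2$ or $3$, let $\mathcal H_v=L^2(x\mid v;\R^\Sigma)$ and $\mathcal K_v=L^2(\tau\mid v)$. For $(v,w)=(v_i,v_j)$ with $1\le i\le j\le3$, define
\[
T_{vw}\colon\mathcal H_v\to\mathcal K_w,\qquad(T_{vw}a)(\tau)=\ip{G(\tau),a}_{\mathcal H_v},
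\]
and let $T_v=T_{vv}$. These operators have Hilbert--Schmidt norm at most $1$. We claim that
\begin{equation}\label{eq:gram}
\|T_{vw}^*T_{vw}-T_v^*T_v\|\le\lambda,\qquad\|T_{vw}T_{vw}^*-T_wT_w^*\|\le\lambda.
\end{equation}
The operators in the first pair are the expectations of $G(\tau)|_{S_v}^{\otimes2}$ given $(v,w)$ and given $v$, so \eqref{eq:sample} applies inside $v$. The kernels of the second pair at $(\tau,\tau')$ are the averages of $\ip{G(\tau,x),G(\tau',x)}$ over $S_v$ and over $S_w$. Given $w$, the face $v$ is independent of $\tau,\tau'$, so \eqref{eq:sample} applies inside $w$.

Let $s(v)$ be the decreasing sequence of eigenvalues of $T_v^*T_v$, padded with zeros. Its sum is at most $1$. By \eqref{eq:gram} and the Hoffman--Wielandt inequality, $\|s(v)-s(w)\|\le2\lambda$. By \eqref{eq:poincare}, $s(v_i)\approx\bar s:=\E s(v_1)$ for $i=1,2,3$.

At most $1/\theta$ entries of $\bar s$ exceed $\theta$. So some open subinterval of $[\theta,2\theta]$ of length $\theta^2/2$ contains no entry. Let $D\le1/\theta$ be the number of entries above it. Call $v$ \emph{typical} if $|s(v)-\bar s|\le\theta^2/8$. For typical $v$ and $w$,
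\[
s_D(v)\ge\theta,\qquad s_{D+1}(v)\le2\theta,\qquad s_D(v)-s_{D+1}(w)\ge\theta^2/4.
\]
(If $D=0$, only the middle inequality is needed, and all vectors below are zero.) Atypical faces have probability $\lambda^2\theta^{-O(1)}$, and all quantities below are bounded by $\theta^{-O(1)}$. So atypical faces do not affect any relation $\approx$.

For typical $v$, let $\phi_v\colon\R^D\to\mathcal H_v$ list the top $D$ orthonormal eigenvectors, and let $\Lambda_v$ be the diagonal matrix of their eigenvalues. Put $P_v=\phi_v\phi_v^*$ and $u_v=T_v\phi_v\Lambda_v^{-1/2}$. Then $u_v$ is an isometry from $\R^D$ onto the top eigenspace of $T_vT_v^*$. We view $u_v(\tau)$ as a row vector; its norm is at most $\theta^{-1/2}$. For atypical $v$ put $u_v=0$ and $P_v=0$.

\paragraph{Creating a cochain.} Let $(v,w)=(v_i,v_j)$ with $i<j$, and let $Z=T_{vw}\phi_v\Lambda_v^{-1/2}$. This is the restriction of $u_v$ to the regions that occur with $w$. By \eqref{eq:gram},
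\[
Z^*Z\approx1,\qquad T_wT_w^*Z\approx Z\Lambda_v.
\]
So the columns of $Z$ are approximate eigenvectors of $T_wT_w^*$, with eigenvalues at least $s_{D+1}(w)+\theta^2/4$. It follows that $Z\approx u_wA$ for $A=u_w^*Z$, and that $A^TA\approx1$. Let $f_{ji}\in O(D)$ be nearest to $A$, or arbitrary if $v$ or $w$ is atypical. Then
\[
u_{v_i}(\tau)\approx u_{v_j}(\tau)f_{ji}.
\]
Applying this to all three pairs gives $u_{v_3}(\tau)(f_{32}f_{21}-f_{31})\approx0$. Given $v_1,v_2,v_3$, the region $\tau$ has its law given $v_3$, and $u_{v_3}$ is an isometry. Hence $\eps(f)\approx0$.

By Theorem~\ref{thm:stab}, there is a gauge with $u_{v_1}(\tau)o_1\approx u_{v_2}(\tau)o_2$. From now on $v=v_1$. By \eqref{eq:poincare},
\[
y_v(\tau):=(u_v(\tau)o_1)^T\approx y(\tau):=\E[y_v(\tau)\mid\tau].
\]
The vector $y(\tau)$ has norm at most $\theta^{-1/2}$, and it is $0$ if $G(\tau)$ is undefined.

\paragraph{Lifting the solution.} Define the $\Sigma\times D$ matrices
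\[
\Psi(x)=\E[G(\tau,x)y(\tau)^T\mid x],\qquad\Psi_v(x)=\E[G(\tau,x)y_v(\tau)^T\mid x,v],
\]
and let $\Theta=\E\Psi(x)^T\Psi(x)$. By \eqref{eq:sample}, $\Psi_v(x)\approx\Psi(x)$, and the expectation of $\Psi^T\Psi$ given $v$, or given $\tau$, is $\approx\Theta$. For typical $v$, as an operator $\R^D\to\mathcal H_v$, we have $\Psi_v=T_v^*u_vo_1=\phi_v\Lambda_v^{1/2}o_1$. Therefore
\[
P_vG(\tau)=\Psi_vy_v(\tau),\qquad\Psi_v^*\Psi_v\approx\Theta,\qquad\Psi_v^*G(\tau)=\Psi_v^*P_vG(\tau)\approx\Theta y(\tau).
\]
Put $z(\tau)=\Theta^{1/2}y(\tau)$. Then $\ip{P_vG(\tau),P_vG(\tau')}\approx\ip{z(\tau),z(\tau')}$ and $|z(\tau)|^2\approx|P_vG(\tau)|^2\le1$. So we may replace $z(\tau)$ by the nearest point of the unit ball, without affecting any relation $\approx$.

For typical $v$, the mean square of $\agr-\ip{P_vG(\tau),P_vG(\tau')}$ is $\sum_{i>D}s_i(v)^2\le2\theta$. The function $a^m$ is $m$-Lipschitz on $[-1,1]$, so
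\[
\E[\agr^m]\le\E\ip{z(\tau),z(\tau')}^m+\eps/3=\big\|\E[z(\tau)^{\otimes m}\mid v]\big\|^2+\eps/3.
\]
Let $\tau_0$ be an independent copy of $\tau$. By \eqref{eq:sample}, the squared norm is at most $\E\ip{z(\tau),z(\tau_0)}^m+\lambda^2$. Since $m$ is odd, we conclude that
\begin{equation}\label{eq:near}
\Pr[\ip{z(\tau),z(\tau_0)}\ge1-\eta]\ge\E[\agr^m]-(1-\eta)^m-\eps/2.
\end{equation}

Let $h(x)=\Psi(x)y(\tau_0)$, and let $g(x)$ be a symbol nearest to $h(x)$. Averaging $\Psi_v^*G(\tau)\approx\Theta y(\tau)$ over $v$ gives $\E[\Psi(x)^TG(\tau,x)\mid\tau]\approx\Theta y(\tau)$. Hence
\[
\E_{x\in S_\tau}|G(\tau,x)-h(x)|^2\approx\E_{x\in S_\tau}|G(\tau,x)|^2-2\ip{z(\tau),z(\tau_0)}+|z(\tau_0)|^2.
\]
The two sides differ by at most $\eta/2$, except with probability $\eps/2$. When they do and the event in \eqref{eq:near} holds, $G(\tau)$ is defined and the left side is at most $5\eta/2$. Each point with $G(\tau,x)\ne g(x)$ has $|G(\tau,x)-h(x)|^2\ge1/2$, so $\dist(G(\tau),g|_{S_\tau})\le5\eta$. Finally, fix the best $\tau_0$.
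\end{proof}

\section{Construction of the Testers}
\subsection{Proof of Theorem~\ref{thm:two}}
Take $d=1$, and let the hyperedges be the sets $S_\tau$, one for each region. Each has $k=p^{625}$ points, and by symmetry each point lies in $p^{625}$ of them. The test samples $v_1,\tau,\tau'$ and compares the two entries on $S_{v_1}$. For every $m$, it accepts with probability at most $\E[\agr^m]$.

Apply Theorem~\ref{thm:decode} with $\eta=\eps/5$, error $\eps/2$, and an odd $m=O(\eps^{-1}\log(1/\eps))$ such that $(1-\eta)^m\le\eps/2$. A prime $p\le(1/\eps)^{O(1)}$ suffices. The sampling property follows from \eqref{eq:sample} and Chebyshev's inequality.\qed

\subsection{From Regions to the Whole Complex}
Let $k\le d$, and let $A$ be a random $k$-subset of the top face $v_0$. Given $v_1$, or given $\tau$, it consists of independent points from $k$ random parts. By Maclaurin's inequality, the moment generating function of the number of these points in a fixed set is at most that of the binomial with the same mean. So Hoeffding's bound applies to $A$.

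\begin{lemma}\label{lem:transfer}
There is $C$ such that the following holds for $\beta\le1/2$, $\eta\le1/100$, $p\ge(d/\beta\eta)^C$ and $e^{-2\eta^2k}\le\beta^4/2$. Let $F$ be a table on $X(k)$. Suppose that for at least a $\beta$ fraction of the regions there is $G(\tau)\colon S_\tau\to\Sigma$ with
\[
\Pr[\dist(F[A],G(\tau)|_A)\le\eta\mid\tau]\ge\beta.
\]
Then $\Agr_{32\eta}(F)\ge\beta/4$.
\end{lemma}
\begin{proof}
Leave $G$ undefined on the other regions. Sample $A,\tau,\tau'$ independently given $v_1$. By Cauchy--Schwarz, with probability at least $\beta^4$ both $G(\tau)$ and $G(\tau')$ are $\eta$-close to $F[A]$ on $A$. By Hoeffding's bound,
\[
\Pr[\agr\ge1-3\eta]\ge\beta^4-e^{-2\eta^2k}\ge\beta^4/2.
\]
Choose an odd $m=O(\eta^{-1}\log(1/\beta))$ such that $r=(1-3\eta)^m$ lies in $[\beta^4/16,\beta^4/8]$. Then
\[
\E[\agr^m]-(1-6\eta)^m\ge r\beta^4/2-r^2\ge3\beta^8/128.
\]
Theorem~\ref{thm:decode} gives $g$ that is $30\eta$-close to $G(\tau)$ on at least a $\beta^8/64$ fraction of the regions.

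Let $\psi(\tau)=\Pr[\dist(F[A],g|_A)\le32\eta\mid\tau]$. On those regions, Hoeffding's bound gives $\psi(\tau)\ge\beta-e^{-2\eta^2k}\ge\beta/2$. By \eqref{eq:sample}, $\psi$ has variance at most $\lambda^2<(\beta/4)^2\beta^8/64$. Therefore $\E\psi\ge\beta/4$.
\end{proof}

\subsection{The Z-test on a Product Space}
Consider a product of $k$ finite sets of equal size. The \emph{Z-test with rate $\gamma$} samples a tuple $S_2$, and a set $A\subseteq[k]$ containing each coordinate independently with probability $\gamma$. It obtains $S_1$ by resampling $S_2$ outside $A$, and $S_3$ by resampling $S_2$ inside $A$. It accepts if $F[S_1]$ and $F[S_2]$ agree on $A$, and $F[S_2]$ and $F[S_3]$ agree outside $A$.

The next lemma is a version of the theorem of Dinur and Livni Navon~\cite{DL}, and the use of reverse hypercontractivity is theirs. We include a proof because we need constants that depend neither on the size of the sets nor on the alphabet.

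\begin{lemma}\label{lem:Z}
For every $\eta\in(0,1)$ there is $c>0$ such that for large $k$, a table that passes the Z-test with rate $\gamma=\eta/4$ with probability $\delta\ge e^{-ck}$ has $\Agr_\eta(F)\ge\delta/2$.
\end{lemma}
\begin{proof}
Let $\xi$ be a small absolute constant times $\eta$, and take $c$ small in terms of $\gamma\xi$. Put $\sigma=e^{-ck}/4$ and $\zeta=e^{-\gamma\xi k/2}$. Let $\Lambda=(A,S_1|_A,F[S_1]|_A)$, which is independent of $S_3$. Given $\Lambda$, consider the tuples $w$ indexed by $[k]\setminus A$. Let $\cC$ be the set of those for which $F[S_1|_A,w]$ agrees with $F[S_1]$ on $A$, and let $f(w)$ be the rest of that entry.

Call a correlated pair $w,w'$ with shared set $I$ \emph{bad} if $w,w'\in\cC$ and $f(w),f(w')$ differ on at least $\xi k$ coordinates of $I$. Given $A\cup I$ and the two full tuples, each coordinate of $A\cup I$ lies in $A$ independently with probability at least $\gamma$. So a pair is bad with probability at most $(1-\gamma)^{\xi k}\le\zeta^2$. Call $\Lambda$ \emph{good} if $|A|\le\eta k/2$ and, given $\Lambda$, both $\frac14$-correlated and $\frac18$-correlated pairs are bad with probability at most $\zeta$. Then $\Lambda$ is good with probability at least $1-\sigma$.

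We claim that for good $\Lambda$ there is $g=(g_j)$ such that
\[
\mathcal D=\{w\in\cC: f(w)_j\ne g_j(w_j)\text{ for more than }\eta k/2\text{ coordinates }j\}
\]
has measure at most $\sigma$. Extend $g$ arbitrarily to $A$. Given the claim, with probability at least $\delta-2\sigma\ge\delta/2$ the test accepts and $F[S_3]$ is $\eta$-close to $g$. Since $\Lambda$ is independent of $S_3$, fixing the best $\Lambda$ proves the lemma.

\paragraph{Constructing $g$.} We may assume that $\cC$ has measure at least $\sigma$. For a uniform tuple $u$, let $w$ be $\frac12$-correlated with $u$, with shared set $E$. Call $u$ \emph{regular} if $\Pr[w\in\cC\mid u]\ge\sigma^{c_0}$. By Fact~\ref{fact:rhc}, the other tuples have measure less than $\sigma$.

For regular $u$, condition on $w\in\cC$. Let $q_j(u)$ be the probability that $j\in E$, and let $a_j(u)\in\R^\Sigma$ be the law of $f(w)_j$ given $j\in E$. Where this is undefined, let $a_j(u)$ be any distribution. The conditional law of $E$ has relative entropy at most $c_0\log(1/\sigma)\le\xi k$. By superadditivity, $q_j(u)\ge1/4$ for all but $O(\xi k)$ coordinates.

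Let $u,u'$ be $\frac12$-correlated with shared set $J$, and sample $(w,E)$ from $u$ and $(w',E')$ from $u'$. Without conditioning, $w,w'$ are $\frac18$-correlated with shared set $E\cap J\cap E'$. For regular $u,u'$, conditioning on $w,w'\in\cC$ multiplies probabilities by at most $\sigma^{-2c_0}$. Hence
\[
\E\Big[1_{u,u'\text{ regular}}\sum_{j\in J}q_j(u)q_j(u')\big(1-\ip{a_j(u),a_j(u')}\big)\Big]\le\xi k+k\zeta\sigma^{-2c_0}\le2\xi k,
\]
and so $\E\sum_{j\in J}(1-\ip{a_j(u),a_j(u')})\lesssim\xi k$.

Put $\bar a_j(u_j)=\E[a_j(u)\mid u_j]$. The noise operator on the other coordinates has second eigenvalue $1/2$. So given $j\in J$ and $u_j$, the inner product has mean at most $\frac12+\frac12|\bar a_j(u_j)|^2$. Thus $\sum_j\E(1-|\bar a_j|^2)\lesssim\xi k$. Let $g_j(u_j)$ be the likeliest symbol under $\bar a_j(u_j)$; its probability is at least $|\bar a_j(u_j)|^2$.

By Markov's inequality, there are an absolute constant $C_1\ge1$ and a set $\mathcal U$ of regular tuples, of measure at least $1/2$, with the following property. For $u\in\mathcal U$, conditioned on $w\in\cC$, with probability at least $1/2$ the entry $f(w)$ differs from $g$ on at most $C_1\xi k$ coordinates of $E$. We fix $\xi=\eta/(16(C_1+1))$.

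\paragraph{Bounding $\mathcal D$.} Suppose that $\mathcal D$ has measure more than $\sigma$. Sample $(w,E)$ and $(w',E')$ independently from the same $u$. By Fact~\ref{fact:rhc}, $u\in\mathcal U$ and $w'\in\mathcal D$ with probability at least $\sigma^{c_0}$. So with probability at least $\sigma^{2c_0}/2$ we have $w'\in\mathcal D$, $w\in\cC$, and $f(w)$ differs from $g$ on at most $C_1\xi k$ coordinates of $E$.

The pair $w,w'$ is $\frac14$-correlated with shared set $I=E\cap E'$. Unless it is bad, $f(w')$ then differs from $g$ on at most $(C_1+1)\xi k=\eta k/16$ coordinates of $I$. But $I$ is independent of $w'$, so for $w'\in\mathcal D$ this has probability at most $e^{-\eta k/64}$ by Chernoff's bound. We get $\sigma^{2c_0}/2\le\zeta+e^{-\eta k/64}$, which is false for small $c$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:canonical}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
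We may assume $\eta\le1/4$. Take $d=k$ and a prime $p\in[e^k,2e^k]$. Then $\lambda\le e^{-k/3}$, and the degree is $2^kp^{O(k^2)}=\exp(O(k^3))$. For a set $B$ of points, the density of $B$ in $S_\tau$ has mean $|B|/n$ and variance at most $\lambda^2$, by \eqref{eq:sample}. Together with Hoeffding's bound, this shows that $X(k)$ is a $(\gamma,e^{-\gamma^2k/2}+4\lambda^2/\gamma^2)$-sampler.

The test samples a region $\tau$. The top faces that occur with $\tau$ form a product space, and the test runs the Z-test with rate $\eta/128$ there. Suppose that it accepts with probability $\delta\ge e^{-ck}$. Then it accepts with probability at least $\delta/2$ on at least a $\delta/2$ fraction of the regions. By Lemma~\ref{lem:Z}, the hypothesis of Lemma~\ref{lem:transfer} holds with distance $\eta/32$ and $\beta=\delta/4$. The numerical conditions of both lemmas hold if $c$ is small and $k$ is large. Hence $\Agr_\eta(F)\ge\delta/16$.
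\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
We may assume $\eta,\gamma\le1/4$. Take a prime $p=(d/\gamma)^{\Theta(1)}$ with a large exponent. Fix a region $\tau$, and extend $F$ arbitrarily to all $k$-subsets of $S_\tau$. Compare the canonical tester given $\tau$ with the test of Fact~\ref{fact:V} on $S_\tau$. Condition the former on its two sets meeting exactly in $I$, and the latter on its points lying in distinct parts. Both events have probability $1-O(k^2/d)=1-O(1/k)$, and the conditional laws are equal.

So on at least a $\delta/2$ fraction of the regions, the test of Fact~\ref{fact:V} accepts with probability at least $\delta/4$. Let $C'$ be the constant of that fact, and let $C$ be much larger. Each such region has a function that is $\eta/32$-close to $F$ on a $(\delta/4)^{C'}-O(1/k)\ge\delta^{O(1)}$ fraction of its $k$-faces. Now apply Lemma~\ref{lem:transfer}.
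\end{proof}

\section{A Lower Bound on the Degree}
The idea is that when the degree is small, queried sets can guess a common name for their intersection, and then answer with that name. For two queries this is the example of~\cite{DG}. For more queries we use fingerprints and containers in the style of~\cite{KW}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Constants in this proof may depend on $q$. Put $\alpha=2(\log\Delta/\log k)^{1/(q-1)}\ge2$ and $k_r=k^{\alpha^{r-1}}$.

\paragraph{Containers.} We define set families $\cC_1\subseteq\cdots\subseteq\cC_{q-1}$, where the members of $\cC_r$ have size at most $k_r$, and each vertex lies in at most $\Delta_r$ of them. Let $\cC_1$ be the hyperedges and $\Delta_1=\Delta$.

Given $\cC_r$, put $K=k_r^{\alpha-1}$. A \emph{fingerprint} is a nonempty subset $A_0$ of a member of $\cC_r$ with $|A_0|\le1+\log\Delta_r/\log K$. Each member contains at most $k_r\Delta_r^{1/(\alpha-1)}$ fingerprints. Let $\cl_r(A_0)$ be the set of vertices lying in at least a $1/K$ fraction of the members that contain $A_0$. Then $|\cl_r(A_0)|\le k_rK=k_{r+1}$.

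Every nonempty subset $A$ of a member contains a fingerprint $A_0$ with $A\subseteq\cl_r(A_0)$. To find it, start from one vertex of $A$, and repeatedly add a vertex of $A\setminus\cl_r(A_0)$. Each step divides the number of members containing $A_0$ by more than $K$.

Let $\cC_{r+1}$ consist of $\cC_r$ and all the sets $\cl_r(A_0)$. If $x\in\cl_r(A_0)$, then $A_0$ lies in a member containing $x$. So we may take $\Delta_{r+1}=2k_r\Delta_r^2$.

\paragraph{The table.} For a hyperedge $S$, let $\cR_1(S)=\{S\}$. Let $\cR_{r+1}(S)$ consist of $\cR_r(S)$ and the sets $\cl_r(A_0)$ for fingerprints $A_0$ contained in members of $\cR_r(S)$. Let $b=b(q)$ be a constant fixed below. The symbols are the vertices and the members of $\cC_{q-1}$. A \emph{candidate} for $S$ is one of the following functions on $S$.
\begin{enumerate}
\item A constant function whose value is a vertex of some member of $\cR_{q-1}(S)$.
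\item For an ordered list of at most $b$ members of $\cR_{q-1}(S)$ covering $S$, the function sending $x$ to the first member that contains $x$.
\end{enumerate}
The number of candidates is at most $N_0$, where
\[
\log N_0\lesssim\frac{\log\Delta}\alpha+\alpha^{q-2}\log k\lesssim(\log\Delta)^{\frac{q-2}{q-1}}(\log k)^{\frac1{q-1}}.
\]
Choose each $F[S]$ independently and uniformly among the candidates for $S$.

\paragraph{Acceptance.} Fix queries $S_1,\ldots,S_q$. We build pairs $(T,W)$ with $T\subsetneq[q]$ and $W\in\cR_{|T|}(S_i)$ for all $i\in T$. Start with the pairs $(\{i\},S_i)$. For $r=2,\ldots,q-1$, consider every two pairs $(T,W),(T',W')$ with $|T|,|T'|<|T\cup T'|=r$ and $W\cap W'\ne\emptyset$. Add the pair $(T\cup T',\cl_{r-1}(A_0))$, where $A_0\subseteq W\cap W'\subseteq\cl_{r-1}(A_0)$. The total number of pairs is bounded in terms of $q$, and we let $b$ be this bound.

If two pairs have $T\cup T'=[q]$ and a common vertex $w$, then the constant $w$ is a candidate for every query. Otherwise, order the pairs by decreasing $|T|$, and label each vertex $x$ with the set $W$ of the first pair $(T,W)$ that contains it. If $x\in S_i$ then $i\in T$, since otherwise $(T,W)$ and $(\{i\},S_i)$ would have produced an earlier pair containing $x$. So the labeling restricts to a candidate on each $S_i$.

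In both cases the queries have mutually consistent candidates, and these are chosen with probability at least $N_0^{-q}$. Hence some table $F$ is accepted with probability at least $N_0^{-q}$.

\paragraph{No global agreement.} Each symbol is assigned by $F$ to a number of vertices bounded in terms of $q,k,\Delta$, because members of $\cR_{q-1}(S)$ lie within bounded distance of $S$. Given $g$, let $B_\sigma$ be the set of vertices $x$ with $g(x)=\sigma$ to which some entry of $F$ assigns $\sigma$. These sets are disjoint and of bounded size. For large $n$, we can merge them into $8b$ groups with at most $n/4b$ vertices each.

An entry of $F$ uses at most $b$ symbols. So if $\dist(F[S],g|_S)\le1/2$, then $S$ has at least $k/2b$ vertices in one group. With $\gamma=1/4b$, the sampling property gives $\Agr_{1/2}(F)\le8b\beta$.
\end{proof}

\end{document}
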